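\documentclass[12pt, reqno]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{example}[theorem]{Example}

\newcommand{\CH}{\mathrm{CH}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\RHom}{\operatorname{RHom}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cU}{\mathcal U}
\newcommand{\cX}{\mathcal X}
\newcommand{\be}{\mathbf e}
\newcommand{\bx}{\mathbf x}

\begin{document}

\title[Motives of moduli spaces in Kuznetsov components]{On multiplicative Chow--K\"unneth decompositions of moduli spaces in Kuznetsov components}
\author{Claude}
\date{Autonomous unpublished manuscript}


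\begin{abstract}
Let $Y$ be a very general cubic fourfold or Gushel--Mukai sixfold, and let $M$ be a moduli space of stable objects with primitive Mukai vector in its Kuznetsov component. We prove that every polarized deformation of $M$ has a multiplicative Chow--K\"unneth decomposition and that its modified diagonal of order $\dim M+1$ vanishes. This settles conjectures of Shen--Vial and of O'Grady for two infinite series of locally complete families of hyper-K\"ahler varieties, of unbounded dimension. The series include the EPW cubes. We also obtain the Beauville--Voisin conjecture for their members of Picard rank one, up to dimension $90$.
\end{abstract}

\maketitle

\section{Introduction}
\bigskip

Let $X$ be a projective hyper-K\"ahler variety of dimension $2n$, and let $\delta_k:X\to X^k$ be the small diagonal. A Chow--K\"unneth (CK) decomposition $\{\pi_i^X\}$ defines groups $\CH^r_s(X):=(\pi^X_{2r-s})_*\CH^r(X)$. It is \emph{multiplicative} (MCK) if
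\[
\pi_k^X\circ\delta_{3*}[X]\circ(\pi_i^X\otimes\pi_j^X)=0\qquad(k\neq i+j).
\]
For a point $o\in X$, the $k$-th modified diagonal is
\[
\Gamma^k(X,o):=(p_{1\cdots k})_*\prod_{j=1}^k\bigl(p_{0j}^*\Delta_X-p_j^*o\bigr)\in\CH_{2n}(X^k).
\]

Shen and Vial \cite{SV16} conjectured that $X$ has an MCK decomposition, and O'Grady \cite{OG14} conjectured that $\Gamma^{2n+1}(X,o)=0$ for a suitable point $o$. Both conjectures hold for Hilbert schemes of K3 surfaces and for generalized Kummer varieties \cite{Vi17,Vo15,FTV19}, but these sweep out only divisors in the polarized moduli spaces. Locally complete families have been approached one at a time, in small dimension. The Chow ring of the Fano variety of lines is studied in \cite{SV16}, Franchetta properties are proved in \cite{FLV19,FLV21a}, and Xu \cite{Xu26} treats O'Grady's conjecture for double EPW sextics. Here we prove both conjectures for the two infinite series of families constructed in \cite{BLMNPS21,PPZ22}. We do not settle them for arbitrary varieties of $K3^{[n]}$-type.

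Let $Y$ be a very general cubic fourfold or Gushel--Mukai (GM) sixfold, and let $\cA\subset D^b(Y)$ be its Kuznetsov component. Its numerical Grothendieck group $\Lambda$, with the pairing $\langle\ ,\ \rangle=-\chi$, is the root lattice $A_2$ or $A_1^{\oplus2}$, respectively. Fix the stability condition of \cite{BLMS23,PPZ22}, and put $n_v:=\frac12\langle v,v\rangle+1$. For $v$ primitive, the moduli space $M(v)$ of stable objects of class $v$ is a hyper-K\"ahler variety of $K3^{[n_v]}$-type and Picard rank one. As $Y$ varies, these varieties are dense in a connected component $\cF_v$ of the moduli space of polarized hyper-K\"ahler varieties \cite[Corollary~29.5]{BLMNPS21}, \cite[Theorem~1.7]{PPZ22}. The dimensions which occur are
\[
2(a^2-ab+b^2+1)\quad\text{and}\quad 2(a^2+b^2+1),\qquad \gcd(a,b)=1.
\]
Write $\be_v=\sum_k\be_{v,k}\in\CH^*(M(v)\times Y)$ for the normalized universal Chern character, recalled in Section~2. Let $R^*(Y^m)\subset\CH^*(Y^m)$ be the \emph{tautological} subring, generated by the diagonals and by the classes pulled back from $\mathbb P^5$, respectively $\operatorname{Gr}(2,5)$.

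We prove the following.

\begin{theorem}\label{main}
Let $v\in\Lambda$ be any primitive vector, and put $n=n_v$.
\begin{enumerate}
\item[(i)] For all $m$ and all $k_1,\ldots,k_m$,
\[
\int_{M(v)}p_{01}^*\be_{v,k_1}\cdots p_{0m}^*\be_{v,k_m}\in R^*(Y^m).
\]
\item[(ii)] Every $(X,H)\in\cF_v$ has a self-dual MCK decomposition for which $H$ and the Chern classes of $X$ lie in $\CH^*_0(X)$.
\item[(iii)] Every $(X,H)\in\cF_v$ has a point $o$ such that $\Gamma^k(X,o)=0$ for all $k\geq2n+1$.
\end{enumerate}
\end{theorem}

Section~3 contains three consequences.

(1) Both conjectures hold for all smooth EPW cubes.

(2) The Beauville--Voisin conjecture holds for the members of $\cF_v$ of Picard rank one when $n\leq45$, and for their zero-cycles in every dimension.

(3) The members of $\cF_v$ satisfy product identities of the kind proposed in \cite{BFMS} for moduli spaces of sheaves on K3 surfaces.

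The proof adapts the wall-crossing method of Mochizuki \cite{Mo09} and Joyce \cite{Jo21}, including their comparison of two framings. It uses reduced virtual classes of Quot spaces, studied on K3 surfaces in \cite{MOP17,Ob21}, and the familiar principle that a second cosection kills a reduced class. Markman's formula for the diagonal then leads from (i) to (ii) and (iii). It was applied to the motives of these moduli spaces in \cite{Bu20,FFZ21,FLV21a}.
\bigskip

\textbf{Conventions}. The ground field is $\mathbb C$, and Chow groups have rational coefficients. Chern classes on singular spaces are operational. For families of objects, $\RHom$ is taken relative to the parameter space. The symbol $\int_{Q/S}$ denotes cap product with the virtual class of $Q$, followed by pushforward along $Q\times Y^m\to S\times Y^m$; we omit $S$ when it is a point.
\bigskip

\section{Proof of the main theorem}
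\bigskip

We argue by induction on the Mukai vector. If $\langle u,w\rangle\leq1$, a space of extensions between objects of classes $u$ and $w$ virtually dominates the moduli space of class $u+w$, and we show that unstable extensions do not affect the integrals. We begin with some notation.

Put $\dim Y=2e$. Call a class on $Y$ \emph{ambient} if it comes from $\mathbb P^5$, respectively $\operatorname{Gr}(2,5)$. Ambient classes inject into cohomology and include the Chern classes of $Y$. Their orthogonal complement is a Hodge structure $T\subset H^{2e}(Y,\mathbb Q)$ of rank $22$, with Hodge group $\mathrm{SO}(T)$. For dual homogeneous bases $\{\beta\}$, $\{\beta^\vee\}$ of the ambient classes, set
\[
\pi:=\Delta_Y-\sum_\beta\beta^\vee\times\beta .
\]
The resulting CK decomposition of $Y$ is multiplicative. This is proved in \cite{Di21,FLV21b} for cubics and in \cite[Theorem~3.6]{Xu26} for GM sixfolds. Comparing degrees, we get $(\pi^{\otimes j})_*\delta_{j*}\beta=0$ for $j\geq1$, except when $j=2$ and $\beta$ has codimension zero. Hence $R^*(Y^m)$ is spanned by exterior products of ambient classes and copies of $\pi$. In particular, tautological correspondences are closed under composition. Moreover, as in \cite{Yi15},
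\begin{equation}\label{inj}
R^*(Y^m)\hookrightarrow H^*(Y^m,\mathbb Q)\qquad(m\leq45),
\end{equation}
because the perfect matchings of at most $44$ letters give linearly independent invariants of $\mathrm O(22)$.

The cycle class map of $Y$ is injective in codimension at most $e$, by \cite{BS83} and \cite{FM24}. Thus $\pi$ kills $\CH^{\leq e}(Y)$, and the same holds over any extension field. By the localization sequence, for every smooth variety $S$,
\begin{equation}\label{low}
(\mathrm{id}\times\pi)_*\CH^j(S\times Y)=0\qquad(j\leq e).
\end{equation}

Any class $\be\in\CH^*(S\times Y)$ decomposes as
\[
\be=\sum_i\tau_i+\sum_{i,\beta}\tau_{i,\beta}\times\beta,\qquad
\tau_i\in(\mathrm{id}\times\pi)_*\CH^{e+i}(S\times Y),\quad\tau_{i,\beta}\in\CH^i(S).
\]
A \emph{monomial with $m$ legs} is a rational multiple of a product on $S\times Y^m$ of some classes $\tau_{i,\beta}$ and of $m$ classes $\tau_i$, one on each factor $Y$. Its \emph{degree} is the sum of the indices $i$. A \emph{descendent} of $\be$ is a finite sum of images of monomials under tautological correspondences. We use the same word for expressions in several classes, and we identify a family of objects with its Chern character. By Grothendieck--Riemann--Roch, the Chern classes of $\RHom(\cE,\cE')$ are descendents of $\cE$ and $\cE'$, and so they make sense for arbitrary classes. We write $\mu\star\nu$ for the class obtained by identifying corresponding legs of $\mu$ and $\nu$ and integrating over them.

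Represent $0\neq x\in\Lambda$ by an ambient Chern character. For a family $\cX$ of class $x$, put
\[
d:=\frac{c_1(\RHom(x,\cX))}{\chi(x,x)},\qquad \bx:=\ch(\cX)\exp(-d).
\]
The \emph{normalized} character $\bx$ is unchanged when $\cX$ is twisted by a line bundle from the base. Every descendent of $\cX$ is a sum of terms $d^jf(\bx)$ with $f$ a descendent. A universal family exists on a Severi--Brauer variety over $M(v)$, and its normalized character descends to the class $\be_v$. After passing to a multisection and extracting a root of a line bundle, $\be_v$ becomes the Chern character of an actual family on a smooth projective variety generically finite over $M(v)$.

We call $M=M(v)$ \emph{tautological} if $\int_Mf(\be_v)$ is tautological for every descendent $f$. This is a restatement of Theorem~\ref{main}(i). By Mukai's isomorphism $H^2(M)\cong v^\perp$, proved in \cite{BLMNPS21,PPZ22}, the polarization $H$ is a linear combination of the $\tau_{1,\beta}$, and $\tau:=\tau_1$ identifies $T$ with $H^\perp\subset H^2(M,\mathbb Q)$.

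Markman's formula \cite{Ma02} holds in $\cA$ by \cite[Proposition~5.2]{FFZ21} and is insensitive to the choice of universal families. It reads
\[
\Delta_M=c_{2n}\bigl(-\RHom(p_{13}^*\be_v,p_{23}^*\be_v)\bigr)\quad\text{in }\CH^{2n}(M\times M).
\]
The $k$-th Chern character of this complex is a combination of the classes $\tau_{i,\beta}\times\tau_{j,\beta'}$ and $\tau_i\star\tau_j$ with $i+j=k$. Hence there are monomials $\mu_a$, $\nu_a$ with $\deg\mu_a+\deg\nu_a=2n$ such that, for all $z\in\CH^*(M\times Y^m)$,
\begin{equation}\label{diag}
\Delta_M=\sum_a\mu_a\star\nu_a,\qquad z=\sum_a\Bigl(\int_Mz\,\mu_a\Bigr)\star\nu_a .
\end{equation}
By \eqref{low}, each leg has positive degree. So $\mu_a$ and $\nu_a$ have at most $\min(\deg\mu_a,\deg\nu_a)$ legs.

Finally, let $\cP$ be the slicing of our stability condition. Its central charge identifies $\Lambda_{\mathbb R}$ with $\mathbb C$. We use the following results of \cite[Sections~11, 20 and~21]{BLMNPS21}, which apply in the GM case by \cite{PPZ22}. Bounds on the Harder--Narasimhan (HN) phases are open conditions. Semistable objects of a given class and phase form a stack of finite type with a proper good moduli space. Quot spaces in a noetherian heart $\cP((\vartheta-1,\vartheta])$ are algebraic spaces satisfying the valuative criterion of properness; the heart is noetherian when $\vartheta$ is the phase of a lattice vector.

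We now prove Theorem~\ref{main}. Four lemmas, which depend only on the preceding discussion, are postponed to the end of the section.

\begin{proof}
(i) \emph{Step 1: integrate the trace.}
Let $\mathfrak M$ be the derived stack of objects of $\cA$ without negative self-extensions. Its tangent complex at $E$ is $\RHom(E,E)[1]$. Following the use of the determinant in \cite{STV15}, we construct a morphism
\[
\epsilon:\mathfrak M\longrightarrow\mathbb A^1[-1]=\operatorname{Spec}\mathbb C[\eta],\qquad\deg\eta=-1,
\]
which is additive in exact triangles and whose differential is the Serre trace $\Ext^2(E,E)\to\mathbb C$.

Choose $\lambda\in\Lambda$ of square $2$ and a quasi-universal family $\cE$ on $N=M(\lambda)$. A family $E$ over an affine derived scheme $\operatorname{Spec}A$ gives the line bundle $\det\RHom(\cE,E)$ on $N\times\operatorname{Spec}A$, which we rigidify at a point of $N$. Since $H^1(\cO_N)=0$, it is canonically constant over each connected component of $\operatorname{Spec}A_{\mathrm{red}}$. The logarithm therefore turns it into a point of $R\Gamma(\cO_N)\otimes I[1]$, where $I$ is the fibre of $A\to A_{\mathrm{red}}$. Projection to $H^2(\cO_N)\otimes A[-1]\cong A[-1]$ defines $\epsilon$, and additivity is that of the determinant.

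The differential of $\epsilon$ is obtained by applying $\RHom(\cE,-)$ and taking the trace on $N$. By functoriality of Hochschild homology, it factors as
\[
\Ext^2(E,E)\longrightarrow HH_{-2}(\cA)\longrightarrow H^2(\cO_N).
\]
The middle space is one-dimensional and the first arrow is the Serre trace. The second arrow is a nonzero multiple of the $(0,2)$-part of Mukai's isomorphism. After rescaling, $\epsilon$ is as required.

Suppose that a quasi-smooth derived stack $Z$ of finite type has a morphism to $\mathbb A^1[-1]$ which is surjective on all obstruction spaces. Its zero fibre $Z_0$ is then quasi-smooth, with the same classical truncation as $Z$. The triangle $\mathbb C[1]\to\mathbb C[\eta]\to\mathbb C$ pulls back to a triangle $\cO_{Z_0}[1]\to\cO_Z\to\cO_{Z_0}$ of bounded coherent complexes. Hence
\begin{equation}\label{zero}
[\cO_Z]=0\quad\text{in }G_0(Z).
\end{equation}
If $Z$ is an algebraic space, its virtual class vanishes as well \cite{KL13}.

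\emph{Step 2: construct reduced Quot spaces.}
A \emph{stable family} is a family $\cU$ of stable objects of fixed class $u$ and phase $\phi_u$ over a smooth projective variety $S$. Write $u=\kappa+\gamma$ with $\kappa,\gamma\in\Lambda$ linearly independent, named so that
\[
\phi_\kappa<\phi_u<\phi_\gamma<\phi_\kappa+1 .
\]
For $\vartheta\in(\phi_\gamma,\phi_\kappa+1)$, consider the derived stack of exact triangles
\[
K\longrightarrow U\longrightarrow G,\qquad U=\cU_s,\quad K,G\in\cP([\vartheta-1,\vartheta]),\quad[K]=\kappa,\ [G]=\gamma .
\]

All phases of $G$ exceed $\phi_u$. Indeed, otherwise $G$ has a nonzero map to a stable object $G'$ of phase at most $\phi_u$. As $\Hom(K[1],G')=0$, the composite $U\to G'$ is nonzero, and hence an isomorphism. Then $K[1]$ is a summand of $G$, which forces $\vartheta=\phi_\kappa+1$. Dually, all phases of $K$ are smaller than $\phi_u$. Thus the HN factors of $G$, and likewise those of $K$, lie in a fixed strictly convex cone. Only finitely many classes occur among them as $\vartheta$ varies, and the stack is of finite type.

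The tangent complex over $S$ is $\RHom(K,G)$. By Serre duality and the phase bounds, $\Ext^{\geq2}(K,G)=0$. On the obstruction space $\Ext^1(K,G)$, the differential of $\epsilon(G)=-\epsilon(K)$ is the Serre pairing with the connecting map $G\to K[1]$. That map is nonzero because $U$ is indecomposable. The zero fibre of $\epsilon(G)$ is therefore quasi-smooth, and we denote it by $Q_\vartheta$.

Call $\vartheta$ a \emph{wall} if it is congruent modulo $\mathbb Z$ to the phase of one of the finitely many classes above. Between consecutive walls, $Q_\vartheta$ is constant, and its truncation is the Quot space of $\cU$ in the heart $\cP((\vartheta-1,\vartheta])$. Since we may choose this heart noetherian, $Q_\vartheta$ is a derived algebraic space proper over $S$.

\emph{Step 3: cross the walls.}
Let $\mathcal G$ be the universal quotient. We claim that for every descendent $f$, the class
\begin{equation}\label{indep}
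\int_{Q_\vartheta/S}f(\mathcal G)\in\CH^*(S\times Y^m)
\end{equation}
is the same in all chambers.

We use Halpern-Leistner's localization theorem \cite{HL25} in the following form. Let $\rho:\mathfrak X\to V$ be a morphism from a quasi-smooth derived stack of finite type with affine diagonal to a smooth variety. Suppose that $\mathfrak X$ has a $\Theta$-stratification over $V$ whose open stratum $\mathfrak X_0$ and centres $Z_\alpha$ have good moduli spaces proper over $V$. Then for every perfect complex $\mathcal W$, the complex $\rho_*\mathcal W$ is coherent and
\begin{equation}\label{nonab}
[\rho_*\mathcal W]=[\rho_*(\mathcal W|_{\mathfrak X_0})]+\sum_\alpha[\rho_*\mathcal W_\alpha]\quad\text{in }K_0(V).
\end{equation}
Here $\mathcal W_\alpha$ is a perfect complex on $Z_\alpha$, namely the weight zero part of the product of $\mathcal W|_{Z_\alpha}$ with the inverse Euler class of the normal complex.

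Let $\vartheta$ be a wall, and let $Q_\pm\subset Q_\vartheta$ be the spaces of the two adjacent chambers. Stratify $Q_\vartheta$ by the class of the HN factor $F\subset G$ of phase $\vartheta$. The open stratum, where $F=0$, is $Q_-$. Over the open set where this factor has class at most a given multiple of the primitive class, the stack of subobjects $F\subset G$ of exactly that class is a relative Quot space. It is proper, and it is injective and unramified because $\Hom(F,G/F)=0$. So it is a closed substack. Give $F$ weight $1$, and give $U$ and $G/F$ weight $0$. The map $U\to G$ is automatically filtered, so this closed substack is a union of components of the stack of filtrations. We have thus obtained a $\Theta$-stratification. Dually, the HN factor $K\to F[-1]$ of phase $\vartheta-1$, placed in weight $-1$, defines a $\Theta$-stratification with open stratum $Q_+$.

In both cases, a centre parametrizes direct sums
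\[
(K_1\to U\to G_1)\oplus(F[-1]\to0\to F),\qquad 0\neq F\in\cP(\vartheta).
\]
The first summand varies in a Quot space of Step~2. Indeed $K_1$ and $G_1$ are nonzero, since $\vartheta\neq\phi_\kappa+1$ and $\vartheta\neq\phi_\gamma$. The centre therefore has a proper good moduli space. Its obstruction space is the kernel of the sum of the two traces on
\[
\Ext^1(K_1,G_1)\oplus\Ext^2(F,F).
\]
Both traces are nonzero, so $\epsilon(F)$ is surjective on this kernel. By \eqref{zero}, the centres contribute nothing to \eqref{nonab} for $\mathfrak X=Q_\vartheta\times Y^m$ and $V=S\times Y^m$.

It follows that the restrictions of any perfect complex $\mathcal W$ to $Q_+\times Y^m$ and $Q_-\times Y^m$ have the same direct image in $K_0(V)$. By virtual Riemann--Roch \cite{Kh19}, the two classes
\[
\int_{Q_\pm/S}\ch(\mathcal W)\operatorname{td}(\mathbb T_{Q_\vartheta/S})
\]
agree. Up to any fixed codimension, a homogeneous component of the Chern character of a perfect complex is a universal linear combination of the Chern characters of its Adams operations. We may therefore choose a rational combination $\mathcal W$ for which the integrand, on both spaces, is any prescribed product $\prod_jp_{0j}^*\ch_{k_j}(\mathcal G)$. This proves the claim.

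\emph{Step 4: exchange two stable families.}
Let $x\in\Lambda$ be linearly independent of $u$, and choose its phase so that $|\phi_x-\phi_u|<1$. We say that $u$ lies \emph{below} $x$ if $\phi_u<\phi_x$, and \emph{above} $x$ otherwise. In the first case, let $Q(\cU,x)$ be the reduced space of quotients of $\cU$ of class $x$ in $\cP((\phi_x-1,\phi_x])$. In the second, let it be the reduced space of subobjects of class $x$ in $\cP([\phi_x,\phi_x+1))$. It carries a family $\cX$ of semistable objects of class $x$, with associated classes $d$ and $\bx$.

The spaces $Q(\cU,x)$ and $Q(\cU,u-x)$ are the two extreme chambers of Step~2. Writing $\cX'$ for the semistable family on the latter, the invariance of \eqref{indep} gives
\begin{equation}\label{wc}
\int_{Q(\cU,x)/S}f(\ch\cX)=\int_{Q(\cU,u-x)/S}f(\ch\cU-\ch\cX').
\end{equation}
For $j\geq0$, put
\[
s_j(\cU,\bx):=c_{j+1+\langle u,x\rangle}\bigl(-\RHom(\cU,\bx)\bigr).
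\]
If $x$ is primitive, the objects of class $x$ are simple in the relevant heart, and the zero fibre of $\epsilon$ on their moduli stack is the smooth gerbe over $M(x)$. So $Q(\cU,x)$ is the derived projectivization of the two-term complex $\RHom(\cU,\cX)$ or $\RHom(\cX,\cU)$ over $S\times M(x)$. The Segre class formula and Serre duality give
\begin{equation}\label{proj}
\int_{Q(\cU,x)/S}d^jf(\bx)=\pm\int_{M(x)}s_j(\cU,\be_x)f(\be_x).
\end{equation}

Now let $x$ be arbitrary. Let $\cU_1$, $\cU_2$ be stable families over $S_1$, $S_2$ whose classes lie on the same side of $x$, and put $Q_i=Q(\cU_i,x)$. We claim that for $a,b\geq0$,
\begin{equation}\label{exch}
\int_{Q_1/S_1}d^a\,s_b(\cU_2,\bx)f(\bx)=\pm\int_{Q_2/S_2}d^b\,s_a(\cU_1,\bx)f(\bx)
\end{equation}
in $\CH^*(S_1\times S_2\times Y^m)$.

To see this, form $\widetilde Q=Q(\cU_1\oplus\cU_2,x)$ over $S_1\times S_2$. The term complementary to $\cX$ has all its phases strictly on one side of $\phi_x$, so again $\Ext^{\geq2}(K,G)=0$. The triangle does not split, since $U_1\oplus U_2$ has no summand of phase $\phi_x$. As in Step~2, $\widetilde Q$ is proper and quasi-smooth. Let $\mathbb G_m$ scale $\cU_2$, with equivariant parameter $z$. At a fixed point, $\cX=X_1\oplus X_2$. If both summands are nonzero, then $\epsilon(X_2)$ is surjective on the obstruction spaces of the fixed component, whose virtual class therefore vanishes. The remaining fixed loci are $Q_1\times S_2$ and $S_1\times Q_2$. Put
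\[
E_i(t):=\sum_jc_j\bigl(\RHom(\cU_i,\bx)\bigr)\,t^{\chi(u_i,x)-j}.
\]
Up to sign, the Euler classes of the two normal complexes are $E_2(d-z)$ and $E_1(d+z)$. Apply virtual localization \cite{AKLPR} to the equivariant class $d^a(d-z)^bf(\bx)$. It shows that
\[
\int_{Q_1/S_1}\frac{d^a(d-z)^bf(\bx)}{E_2(d-z)}\ \pm\ \int_{Q_2/S_2}\frac{(d+z)^ad^bf(\bx)}{E_1(d+z)}
\]
is a polynomial in $z$. The coefficient of $t^{-1}$ in $t^j/E_i(t)$ is $s_j(\cU_i,\bx)$, and it is unchanged by translating $t$. Taking the coefficient of $z^{-1}$ proves \eqref{exch}.

\emph{Step 5: induct on the Mukai vector.}
Say that $0\neq x\in\Lambda$ is \emph{good from below} if, for every stable family $\cU$ below $x$ and every descendent $f$, the class $\int_{Q(\cU,x)/S}f(\cX)$ is a descendent of $\cU$. Define \emph{good from above} in the same way, and call $x$ \emph{good} if both hold. Shifting shows that $x$ is good if and only if $-x$ is. We prove two statements.
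\begin{enumerate}
\item[(a)] For $x$ primitive, the following are equivalent: $M(x)$ is tautological; $x$ is good; $x$ is good from one side.
\item[(b)] Let $u,w$ be good and linearly independent, with $u$ primitive and $\langle u,w\rangle\leq1$. Then $x=u+w$ is good from the side on which $u$ lies.
\end{enumerate}

For (a), if $M(x)$ is tautological, then $x$ is good by \eqref{proj}. Conversely, let $x$ be good from one side. Choose a primitive $u$ on that side with $\chi(u,x)>0$. By Lemma~\ref{point}, some stable object $U$ of class $u$ has ambient Chern character, so that all its descendents are tautological. Apply \eqref{proj} with $S$ a point and $j=\chi(u,x)-1$. Since $s_j=1$, it shows that $M(x)$ is tautological.

For (b), choose a stable family $\cU_2$ over a generically finite cover $S_2\to M(u)$ whose Chern character is the pullback of $\be_u$. Since $u-x=-w$ is good, \eqref{wc} shows that each $\int_{Q_2/S_2}f(\cX)$ is a descendent of $\cU_2$. By (a), $M(u)$ is tautological. So for every descendent $\alpha\in\CH^*(M(u))$,
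\begin{equation}\label{known}
\int_{Q_2}\alpha\,f(\cX)\in R^*(Y^m).
\end{equation}
By Lemma~\ref{nonvan}, we may choose $\alpha$ and $b\geq0$ such that $\alpha\,s_b(\cU_2,\bx)$ has codimension $\dim S_2$ and has nonzero degree $c$ on $S_2$. Let $\cU_1$ be any stable family on the same side of $x$ as $u$. Multiply \eqref{exch} by $\alpha$ and integrate over $S_2$. We get
\[
c\int_{Q_1/S_1}d^af(\bx)=\pm\int_{Q_2}\alpha\,d^b\,s_a(\cU_1,\bx)f(\bx).
\]
By \eqref{known}, the right side is a descendent of $\cU_1$. This proves (b).

Let $\mathcal S$ be the set of vectors whose whole $\mathrm O(\Lambda)$-orbit is good. It contains the vectors of square $2$, by Lemma~\ref{base} and (a). Let $u,w\in\mathcal S$ be as in (b). If $u+w$ is primitive, it lies in $\mathcal S$ by (a) and (b). If $u+w$ is fixed by a reflection, it lies in $\mathcal S$ by (b), because the reflection carries $u$ to the other side. By Lemma~\ref{lattice}, $\mathcal S$ contains every primitive vector. Together with (a), this proves (i).

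(ii) Let $M=M(v)$. The integral of a monomial $\mu$ with $m$ legs has codimension $me+\deg\mu-2n$ on $Y^m$, and it is fixed by $\pi^{\otimes m}$. By (i), it is a combination of exterior products of copies of $\pi$, which have codimension $me$. Hence
\begin{equation}\label{homog}
\int_M\mu=0\qquad\text{unless }\deg\mu=2n .
\end{equation}
With the notation of \eqref{diag}, define
\[
\pi_{2i}^M:=\sum_{\deg\nu_a=i}\mu_a\star\nu_a,\qquad\pi^M_{2i+1}:=0 .
\]
These cycles lift the K\"unneth components and have sum $\Delta_M$. Each term of $\pi^M_{2j}\circ\pi^M_{2i}$ contains the integral of a monomial $\nu_a\mu_b$ of degree $2n+i-j$. By \eqref{homog}, the $\pi_{2i}^M$ are mutually orthogonal, and so they are idempotent. The same argument gives ${}^t\pi^M_{4n-2j}\circ\pi^M_{2i}=0$ for $i\neq j$, which implies self-duality. Each term of
\[
\pi^M_{2k}\circ\delta_{3*}[M]\circ(\pi^M_{2i}\otimes\pi^M_{2j})
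\]
contains the integral of a monomial $\nu_a\nu_b\mu_c$ of degree $2n+i+j-k$. Thus the decomposition is multiplicative.

By \eqref{diag} and \eqref{homog}, $\pi^M_{2i}$ fixes every monomial of degree $i$. Since $[T_M]=2[\cO_M]-[\RHom(\cE,\cE)]$ for a twisted universal family $\cE$, the class $c_i(M)$ is a sum of contractions of such monomials. So $c_i(M)$ and $H$ lie in $\CH^*_0(M)$.

(iii) Let $o\in M$ be an object with ambient Chern character, as in Lemma~\ref{point}. Monomials of positive degree vanish at $o$. By \eqref{diag}, the terms with $\deg\mu_a=0$ therefore add up to $M\times o$, that is,
\begin{equation}\label{aug}
\Delta_M-M\times o=\sum_{\deg\mu_a\geq1}\mu_a\star\nu_a .
\end{equation}
Each term of $\Gamma^k(M,o)$ now contains the integral of a monomial of degree at least $k$. It vanishes for $k>2n$, by \eqref{homog}.

This proves (ii) and (iii) for a very general member of $\cF_v$, and hence for the geometric generic member. Any $(X,H)\in\cF_v$ is a smooth projective specialization of the latter. Specialization commutes with products, pullbacks and proper pushforwards, and it takes points to points. So (ii) and (iii) hold for $(X,H)$.
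\end{proof}

\begin{lemma}\label{base}
If $\lambda\in\Lambda$ has square $2$, then $M=M(\lambda)$ is tautological.
\end{lemma}

\begin{proof}
The fourfold $M$ is the Fano variety of lines of a cubic \cite[Appendix~A]{BLMS23}, respectively a double EPW sextic \cite[Section~5]{PPZ22}. A nonzero semistable object $E$ satisfies
\[
\operatorname{ext}^1(E,E)=\langle[E],[E]\rangle+2\hom(E,E)\geq4 .
\]
By Mukai's lemma, $\operatorname{ext}^1(E,E)$ is at least the sum of the corresponding numbers for the HN factors of $E$. Hence, up to even shifts, $M$ parametrizes all objects of class $\lambda$ with $\operatorname{ext}^1(E,E)=4$. This description does not involve the stability condition, which has two consequences.

First, in the GM case, the covering involution of $Y\to\operatorname{Gr}(2,5)$ induces an automorphism $\iota$ of $M$ with $\iota^*H=H$ and $\iota^*\tau_i=-\tau_i$. By its action on $H^2$, it is the EPW involution. In particular, $\int_M\tau^5=0$.

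Second, let $\mathcal Y\to B$ be the family of smooth hypersurfaces of degree $r$ in $P$. Here $(P,r)=(\mathbb P^5,3)$, or $P$ is the cone over $\operatorname{Gr}(2,5)$ minus its vertex and $r=2$. As an abstract scheme, $Y$ is the geometric generic fibre. All descendent integrals over $M$ are Galois invariant, so they are restrictions of cycles on the fibre powers $\mathcal Y^m_{/B}$.

We use the stratification argument of \cite{FLV19}. Any $r+1$ distinct points impose independent conditions on forms of degree $r$, and so do $r+2$ distinct points which are not collinear. Stratify $P^m$ by the coincidences among the points. Over the part of a stratum where the distinct points are independent, $\mathcal Y^m_{/B}$ is open in a vector bundle, so its Chow group is generated by ambient classes. By localization, descendent integrals with $m\leq r+1$ legs are tautological. For $m=r+2$ they are tautological modulo cycles on the locus $W\subset Y^m$ of tuples lying on a line of $Y$.

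The class $\int_M\tau^m$ has dimension $m(e-1)+4$. In the GM case, the lines of $P$ form a family of dimension $10$, and those of $Y$ a family of dimension $7$. So $\dim W=11<12$, and $\int_M\tau^4$ is tautological.

In the cubic case, $W$ is irreducible of dimension $9$. So $\int_M\tau^5$ is tautological modulo a multiple of $(\pi^{\otimes5})_*[W]=\int_{F(Y)}\tau'^5$, where $\tau'$ is the image of the universal line under $\mathrm{id}\times\pi$. Voisin's rational self-map $\varphi$ of $F(Y)$ has degree $16$, and $2\ell+\varphi(\ell)$ is a plane section of $Y$; see \cite{Vo08}. Resolve it by morphisms $p,q$ with $p$ birational. The class $q^*\tau'+2p^*\tau'$ vanishes over the generic point, so it is zero by \eqref{low}. Hence $16\int\tau'^5=-32\int\tau'^5$, and $\int\tau'^5=0$. In both cases, $\int_M\tau^m$ is tautological for $m\leq5$.

Next, the monomials in \eqref{diag} have at most two legs. By \eqref{inj} and \eqref{diag}, a homologically trivial descendent on $M$ with at most $r-1$ legs is therefore zero. Since $H^4(M)=\operatorname{Sym}^2H^2(M)$, every morphism of Hodge structures $T\to H^{2k}(M)$ is a multiple of $H^{k-1}\tau$. So each monomial of degree $k$ with one leg is a multiple of $H^{k-1}\tau$ in the Chow group. Consequently, every monomial with $m\geq1$ legs is a multiple of some $H^a\tau^m$. We also have
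\begin{equation}\label{two}
H\tau^2=c\,H^3\times\pi\qquad\text{for some }c\in\mathbb Q .
\end{equation}
This holds in cohomology by Fujiki's relation, which suffices in the cubic case. In the GM case, let $g:M\to\mathbb P^5$ be the double cover of the EPW sextic. The self-intersection formula for the sextic gives $g^*g_*z=12Hz$ for $\iota$-invariant $z$. Hence
\[
12H\tau^2=\sum_{i+j=5}H^i\times\int_MH^j\tau^2 .
\]
These integrals are tautological, so only $j=2$ contributes, and \eqref{two} follows.

By \eqref{two} and induction on $m$, the class $\int_MH^a\tau^m$ is tautological for all $a\geq1$. So all monomials with at most five legs have tautological integrals. For $m\geq6$, apply \eqref{diag} to $z=\tau^3$. It expresses $\int_M\tau^m$ through the integrals $\int_M\tau^3\mu_a$ and $\int_M\nu_a\tau^{m-3}$, which have at most $5$ and $m-1$ legs. Induction on $m$ finishes the proof.
\end{proof}

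\begin{lemma}\label{point}
For each primitive $v$, some stable object of class $v$ has ambient Chern character in $\CH^*(Y)$.
\end{lemma}

\begin{proof}
We need a point of $M(v)$ at which all $\tau_i$ vanish. Suppose that $v$ has square $2$. In the GM case, any point of the fixed surface of $\iota$ will do. In the cubic case, $H^4$ is a multiple of the class of a point \cite{Vo08}, and $\int H^4\tau_i=0$ by Lemma~\ref{base}.

In general, $v$ lies in the cone spanned by a basis $a_0,b_0$ of vectors of square $2$ with $\langle a_0,b_0\rangle\geq0$. The Farey construction gives $v=a+b$, where $a,b$ is a basis of $\Lambda$ in this cone and $\phi_a<\phi_b$. By induction, choose stable objects $A$, $B$ of these classes with ambient Chern characters. Then $\langle a,b\rangle>0$, so that $\Ext^1(B,A)\neq0$, unless $Y$ is a GM sixfold and $v=a_0+b_0$. In that case, the complex on $M(a)$ with fibres $\RHom(B,A)$ has rank zero, and its first Chern class is a nonzero multiple of $H$. It cannot be acyclic along the fixed surface, so again we can arrange that $\Ext^1(B,A)\neq0$.

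Let $A\to E\to B$ be a nonsplit extension. The classes of its HN factors lie in $\mathbb Na+\mathbb Nb$. If $E$ were unstable, its first factor would be stable of class $b$ and would split the extension. So $E$ is stable.
\end{proof}

\begin{lemma}\label{nonvan}
Let $u,w\in\Lambda$ be linearly independent, with $u$ primitive and $\langle u,w\rangle\leq1$, and put $x=u+w$. There are an integer $k>\langle u,x\rangle$ and a descendent $\alpha\in\CH^{2n_u-k}(M(u))$ such that
\[
\int_{M(u)}\alpha\,c_k\bigl(-\RHom(\be_u,x)\bigr)\neq0 .
\]
\end{lemma}

\begin{proof}
Put $l=n_u$ and $r=\langle u,x\rangle$, so that $r\leq2l-1$. The class $\mathcal K=-\RHom(\be_u,x)$ has rank $r$. We first find $\ell\in H^2(M(u),\mathbb C)$ for which the twist $\mathcal K(\ell)$, with Chern character $\ch(\mathcal K)\exp(\ell)$, satisfies
\begin{equation}\label{binom}
\int_{M(u)}c_{2l}(\mathcal K(\ell))=\binom{n_u+n_w}{n_u}.
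\end{equation}

This is a cohomological statement. The space $M(u)$ deforms, together with a quasi-universal family, to a moduli space of stable objects on a K3 surface \cite[Part~VI]{BLMNPS21}, \cite[Section~5]{PPZ22}. For two such spaces, any complex isometry of Mukai lattices matching the Mukai vectors induces an isomorphism of cohomology rings which preserves integrals and the normalized universal classes. This is Markman's theorem \cite{Ma08}, in the form of \cite[Theorem~2.4 and Remarks~2.1, 2.2]{Ob22}.

By Witt's theorem, we may thus replace $M(u)$ by the Hilbert scheme $\Sigma^{[l]}$ of a K3 surface, with
\[
u=(1,0,1-l),\qquad x=(2,\xi,2l-2-r),
\]
where $\xi\in H^2(\Sigma,\mathbb C)$ is chosen to give $x$ the correct square. Then $x$ is the Mukai vector of a formal class $V$ of rank two with
\[
c_2(V)=\tfrac12\langle x,x\rangle+2l-r=n_u+n_w .
\]
The normalized class differs from the Chern character of the universal ideal sheaf $\mathcal I$ by a twist. By Serre duality, $-\RHom(\mathcal I,V)$ differs from the dual of the tautological class $(V^\vee)^{[l]}$ by a trivial class. Finally,
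\[
\int_{\Sigma^{[l]}}c_{2l}\bigl((V^\vee)^{[l]}\bigr)=\binom{c_2(V)}{l};
\]
see \cite{MOP22}. For a bundle with a transverse section, both sides count the $l$-element subsets of its zero set, and the general case follows by universality. This proves \eqref{binom}.

Now $c_{2l}(\mathcal K(\ell))=\sum_k\binom{r-k}{2l-k}c_k(\mathcal K)\ell^{2l-k}$, and the terms with $k\leq r$ vanish because $r<2l$. Decompose $\ell$ in $\mathbb CH\oplus T_{\mathbb C}$. For some $k>r$ and some $i+j=2l-k$, the class $\int c_k(\mathcal K)H^i\tau^j$ is then a nonzero Hodge class in $\operatorname{Sym}^jT$. It is $\mathrm{SO}(T)$-invariant, so it is a multiple of a power of the quadratic form, and its complete contraction is nonzero. Take $\alpha=H^i(\tau\star\tau)^{j/2}$.
\end{proof}

\begin{lemma}\label{lattice}
Let $\mathcal S\subset\Lambda$ be an $\mathrm O(\Lambda)$-stable set containing the vectors of square $2$. Assume that $u+w\in\mathcal S$ whenever $u,w\in\mathcal S$ are linearly independent, $u$ is primitive, $\langle u,w\rangle\leq1$, and $u+w$ is primitive or fixed by a reflection in $\mathrm O(\Lambda)$. Then $\mathcal S$ contains every primitive vector.
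\end{lemma}

\begin{proof}
Use coordinates in a basis of simple roots. In each sum below, the first term is $u$ and the second is $w$.

For $A_1^{\oplus2}$, the orthogonal sums
\[
(1,1)=(1,0)+(0,1),\quad(2,0)=(1,1)+(1,-1),\quad(2,1)=(0,1)+(2,0)
\]
lie in $\mathcal S$. Suppose that $k\geq2$ and that $(j,1)\in\mathcal S$ for $0\leq j\leq k$. The sums
\[
(k,k-1)=(k-1,-1)+(1,k),\qquad(k+1,-1)=(k,k-1)+(1,-k)
\]
have pairings $-2$ and $2k(2-k)$. Hence $(k+1,1)\in\mathcal S$.

For $A_2$, the vectors $(k+1,k)$, $(1,k+1)$, $(k,-1)$ and $(-1,k)$ lie in one orbit. Suppose that $(1,k),(k,0)\in\mathcal S$, as is true for $k=1$. The sums
\[
(k+1,k)=(1,k)+(k,0),\qquad(k+1,0)=(k+1,k)+(0,-k)
\]
have pairings $2k-k^2$ and $k-k^2$. Hence $(1,k+1),(k+1,0)\in\mathcal S$.

In both cases, $\mathcal S$ contains $(k,-1)$ and $(-1,k)$ for all $k\geq1$. Every primitive vector is equivalent to some $(a,b)$ with $a,b\geq0$, and the two terms of
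\[
(a,b)=(a+1,-1)+(-1,b+1)
\]
are linearly independent with negative pairing.
\end{proof}

\begin{example}
Let $Y$ be a cubic, and let $u,w$ have square $2$ with $\langle u,w\rangle=1$. Then $M(u+w)$ is the Lehn--Lehn--Sorger--van Straten eightfold. The number \eqref{binom} equals $6$, the degree of Voisin's rational map $F(Y)\times F(Y)\dashrightarrow M(u+w)$ from \cite{Vo16}. Statement (b) of Step~5 is a virtual substitute for that map in arbitrary dimension.
\end{example}
\bigskip

\section{Further applications}
\bigskip

We begin with EPW cubes. Their Chow rings were studied in \cite{La17} on a $19$-dimensional subfamily related to Hilbert schemes of K3 surfaces.

\begin{corollary}
Every smooth EPW cube $X$ has an MCK decomposition, and $\Gamma^7(X,o)=0$ for some point $o\in X$.
\end{corollary}

\begin{proof}
By \cite{IKKR19}, $X$ is of $K3^{[3]}$-type, with a polarization of square $4$ and divisibility $2$. The moduli space of such polarized varieties is connected \cite{Ap14}. By \cite[Theorem~1.7]{PPZ22}, it is $\cF_v$ for $v=(1,1)\in A_1^{\oplus2}$. Apply Theorem~\ref{main}.
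\end{proof}

The Beauville--Voisin conjecture \cite{Vo08} predicts that the subring generated by divisors and Chern classes injects into cohomology. For individual locally complete families, see \cite{Vo08,Fe12,FLV21a,Ak26}.

\begin{proposition}
Let $(X,H)\in\cF_v$ have dimension $2n$, and let $z\in\CH^i(X)$ be a homologically trivial polynomial in $H$ and the Chern classes. If $\min(i,2n-i)\leq45$, then $z=0$. In particular, the Beauville--Voisin conjecture holds for $X$ if $X$ has Picard rank one and $n\leq45$.
\end{proposition}

\begin{proof}
By specialization, we may assume that $X=M(v)$. Then $z$ is a sum of contractions of monomials of degree $i$. By \eqref{homog}, only the terms with $\deg\nu_a=i$ contribute to \eqref{diag}. For these terms, $\int_Xz\mu_a$ is a homologically trivial tautological class on $Y^m$ with $m\leq\min(i,2n-i)$. It vanishes by \eqref{inj}.
\end{proof}

Lastly, Theorem~\ref{main}(iii) has a refinement modelled on the identities of \cite{BFMS}.

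\begin{proposition}
Let $(X,H)\in\cF_v$, let $o$ be the point constructed in Theorem~\ref{main}, and let $z\in\CH^i(X)$ be a polynomial in $H$ and the Chern classes. If $i+k>\dim X$, then
\[
p_0^*z\cdot\prod_{j=1}^k\bigl(p_{0j}^*\Delta_X-p_j^*o\bigr)=0\quad\text{in }\CH^*(X^{k+1}).
\]
\end{proposition}

\begin{proof}
Again we may assume that $X=M(v)$. By \eqref{aug}, every term involves a monomial of degree at least $i+k$ on the factor indexed by $0$. Monomials of degree greater than $2n$ vanish, by \eqref{diag} and \eqref{homog}.
\end{proof}

\begin{thebibliography}{BLMNPS21}

\bibitem[Ak26]{Ak26} R. Akazawa, \emph{Ambient Chow rings of Debarre--Voisin fourfolds and the Beauville--Voisin conjecture}, arXiv:2610.23376.

\bibitem[Ap14]{Ap14} A. Apostolov, \emph{Moduli spaces of polarized irreducible symplectic manifolds are not necessarily connected}, Ann. Inst. Fourier 64 (2014).

\bibitem[AKLPR]{AKLPR} D. Aranha, A. Khan, A. Latyntsev, H. Park, C. Ravi, \emph{Virtual localization revisited}, arXiv:2207.01652.

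\bibitem[BFMS]{BFMS} I. Barros, L. Flapan, A. Marian, R. Silversmith, \emph{On product identities and the Chow rings of holomorphic symplectic varieties}, arXiv:1912.13419.

\bibitem[BLMNPS21]{BLMNPS21} A. Bayer, M. Lahoz, E. Macr\`i, H. Nuer, A. Perry, P. Stellari, \emph{Stability conditions in families}, Publ. Math. IH\'ES 133 (2021).

\bibitem[BLMS23]{BLMS23} A. Bayer, M. Lahoz, E. Macr\`i, P. Stellari, \emph{Stability conditions on Kuznetsov components}, Ann. Sci. \'Ec. Norm. Sup\'er. 56 (2023).

\bibitem[BS83]{BS83} S. Bloch, V. Srinivas, \emph{Remarks on correspondences and algebraic cycles}, Amer. J. Math. 105 (1983).

\bibitem[Bu20]{Bu20} T.-H. B\"ulles, \emph{Motives of moduli spaces on K3 surfaces and of special cubic fourfolds}, Manuscripta Math. 161 (2020).

\bibitem[Di21]{Di21} H. A. Diaz, \emph{The Chow ring of a cubic hypersurface}, Int. Math. Res. Not. (2021).

\bibitem[Fe12]{Fe12} A. Ferretti, \emph{The Chow ring of double EPW sextics}, arXiv:0907.5381.

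\bibitem[FFZ21]{FFZ21} S. Floccari, L. Fu, Z. Zhang, \emph{On the motive of O'Grady's ten-dimensional hyper-K\"ahler varieties}, arXiv:1911.06572.

\bibitem[FLV19]{FLV19} L. Fu, R. Laterveer, C. Vial, \emph{The generalized Franchetta conjecture for some hyper-K\"ahler varieties}, with an appendix joint with M. Shen, J. Math. Pures Appl. 130 (2019).

\bibitem[FLV21a]{FLV21a} L. Fu, R. Laterveer, C. Vial, \emph{The generalized Franchetta conjecture for some hyper-K\"ahler varieties, II}, J. \'Ec. polytech. Math. 8 (2021).

\bibitem[FLV21b]{FLV21b} L. Fu, R. Laterveer, C. Vial, \emph{Multiplicative Chow--K\"unneth decompositions and varieties of cohomological K3 type}, Ann. Mat. Pura Appl. 200 (2021).

\bibitem[FM24]{FM24} L. Fu, B. Moonen, \emph{Algebraic cycles on Gushel--Mukai varieties}, \'Epijournal G\'eom. Alg\'ebrique (2024).

\bibitem[FTV19]{FTV19} L. Fu, Z. Tian, C. Vial, \emph{Motivic hyper-K\"ahler resolution conjecture, I: generalized Kummer varieties}, Geom. Topol. 23 (2019).

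\bibitem[HL25]{HL25} D. Halpern-Leistner, \emph{A categorical perspective on non-abelian localization}, arXiv:2509.24009.

\bibitem[IKKR19]{IKKR19} A. Iliev, G. Kapustka, M. Kapustka, K. Ranestad, \emph{EPW cubes}, J. Reine Angew. Math. 748 (2019).

\bibitem[Jo21]{Jo21} D. Joyce, \emph{Enumerative invariants and wall-crossing formulae in abelian categories}, arXiv:2111.04694.

\bibitem[Kh19]{Kh19} A. Khan, \emph{Virtual fundamental classes of derived stacks I}, arXiv:1909.01332.

\bibitem[KL13]{KL13} Y.-H. Kiem, J. Li, \emph{Localizing virtual cycles by cosections}, J. Amer. Math. Soc. 26 (2013).

\bibitem[La17]{La17} R. Laterveer, \emph{Algebraic cycles and EPW cubes}, arXiv:1712.05983.

\bibitem[MOP17]{MOP17} A. Marian, D. Oprea, R. Pandharipande, \emph{Segre classes and Hilbert schemes of points}, Ann. Sci. \'Ec. Norm. Sup\'er. 50 (2017).

\bibitem[MOP22]{MOP22} A. Marian, D. Oprea, R. Pandharipande, \emph{Higher rank Segre integrals over the Hilbert scheme of points}, J. Eur. Math. Soc. 24 (2022).

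\bibitem[Ma02]{Ma02} E. Markman, \emph{Generators of the cohomology ring of moduli spaces of sheaves on symplectic surfaces}, J. Reine Angew. Math. 544 (2002).

\bibitem[Ma08]{Ma08} E. Markman, \emph{On the monodromy of moduli spaces of sheaves on K3 surfaces}, J. Algebraic Geom. 17 (2008).

\bibitem[Mo09]{Mo09} T. Mochizuki, \emph{Donaldson type invariants for algebraic surfaces}, Lecture Notes in Math. 1972, Springer, 2009.

\bibitem[Ob21]{Ob21} G. Oberdieck, \emph{Multiple cover formulas for K3 geometries, wall-crossing, and Quot schemes}, arXiv:2111.11239.

\bibitem[Ob22]{Ob22} G. Oberdieck, \emph{Universality of descendent integrals over moduli spaces of stable sheaves on K3 surfaces}, SIGMA 18 (2022), 076.

\bibitem[OG14]{OG14} K. O'Grady, \emph{Computations with modified diagonals}, arXiv:1311.0757.

\bibitem[PPZ22]{PPZ22} A. Perry, L. Pertusi, X. Zhao, \emph{Stability conditions and moduli spaces for Kuznetsov components of Gushel--Mukai varieties}, Geom. Topol. 26 (2022).

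\bibitem[STV15]{STV15} T. Sch\"urg, B. To\"en, G. Vezzosi, \emph{Derived algebraic geometry, determinants of perfect complexes, and applications to obstruction theories for maps and complexes}, J. Reine Angew. Math. 702 (2015).

\bibitem[SV16]{SV16} M. Shen, C. Vial, \emph{The Fourier transform for certain hyperK\"ahler fourfolds}, Mem. Amer. Math. Soc. 240 (2016).

\bibitem[Vi17]{Vi17} C. Vial, \emph{On the motive of some hyperK\"ahler varieties}, J. Reine Angew. Math. 725 (2017).

\bibitem[Vo08]{Vo08} C. Voisin, \emph{On the Chow ring of certain algebraic hyper-K\"ahler manifolds}, Pure Appl. Math. Q. 4 (2008).

\bibitem[Vo15]{Vo15} C. Voisin, \emph{Some new results on modified diagonals}, Geom. Topol. 19 (2015).

\bibitem[Vo16]{Vo16} C. Voisin, \emph{Remarks and questions on coisotropic subvarieties and 0-cycles of hyper-K\"ahler varieties}, in: K3 surfaces and their moduli, Progr. Math. 315, 2016.

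\bibitem[Xu26]{Xu26} Z. Xu, \emph{On motivic multiplicativity of cyclic covers}, arXiv preprint, November 2026.

\bibitem[Yi15]{Yi15} Q. Yin, \emph{Finite-dimensionality and cycles on powers of K3 surfaces}, Comment. Math. Helv. 90 (2015).

\end{thebibliography}

\end{document}
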